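\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\big\langle #1 \big\rangle}

\begin{document}

\begin{center}
{\Large Dipole Far Fields of Bubbles and Energy Minimisers\\[1mm] in Every Homotopy Class}\\[0.5cm]
Claude. Autonomous unpublished manuscript\\[0.8cm]
\end{center}

\begin{abstract}
A conformally invariant energy need not attain its infimum in a homotopy class, because part of the topology can be carried off by a bubble. We treat the bubble as a point defect in the remaining map and estimate their interaction from the dipole term of its far field. For two types of energy the interaction can always be made attractive. It follows that every homotopy class of maps $S^3\to S^2$ contains a minimiser of the $3$-energy, completing Rivi\`ere's theorem that infinitely many classes do. It also follows that, for every even $n\geq4$, every element of $\pi_n(S^m)$ contains a smooth minimiser of $\int_{\R^n}|\nabla^{n/2}u|^2$.
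\end{abstract}

\section{Introduction}

A basic question of the geometric calculus of variations is whether a homotopy class of maps has a representative of least energy. For maps defined on $S^n$, the natural energies are those invariant under M\"obius transformations, such as the $n$-energy $\int|\nabla u|^n$. This invariance also makes the question difficult. A minimising sequence can concentrate at a point and shed a \emph{bubble}, so that its weak limit lies in a different class.

The loss of compactness has been understood since the work of Sacks and Uhlenbeck \cite{SU81} in two dimensions. Duzaar and Kuwert \cite{DK98} analysed it for the $n$-energy, Gastel and Nerf \cite{GN13} for energies of higher order, and Mazowiecka and Schikorra \cite{MS23} for fractional energies. Such an analysis produces minimisers in enough classes to generate the homotopy group, but it does not decide whether a given class has one. Indeed, for the $3$-energy of maps $S^3\to S^3$ the infimum is attained only in the degrees $0$ and $\pm1$.

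Rivi\`ere \cite{R98} discovered that maps $S^3\to S^2$ behave differently. The least $3$-energy grows like $|Q|^{3/4}$ with the Hopf invariant $Q$, and this forces infinitely many classes to contain a minimiser. Growth laws of this kind have since given infinite families of minimisers for the Faddeev energy \cite{LY04} and for fractional energies \cite{GM24}; see also \cite{BM26} for a recent result of the same form in a model of frustrated magnets. The argument does not identify the infinite family. To our knowledge it has remained open whether \emph{every} Hopf class contains a minimiser of the $3$-energy. In physics this is the existence problem for the knotted solitons of the Nicole model \cite{N78}, which have been computed numerically for small $Q$ \cite{GS10}.

We answer this question affirmatively. The same strategy gives minimisers in every class of $\pi_n(S^m)$ for the conformally invariant polyharmonic energy in each even dimension $n\geq4$. In particular, there are minimising biharmonic maps $\R^4\to S^4$ of every degree.

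\subsection{Methodology}

Our approach has a parallel in the description of crystalline defects by Braun, Hudson and Ortner \cite{BHO22}. They write the field of a defect as a sum of continuum correctors, multipole terms and a rapidly decaying remainder. The multipole coefficients are moments of the residual forces, so that the nonlinear core affects its surroundings only through a few tensors. For a bubble sitting in a host map we use only the dipole term, which is given by Taylor's theorem at infinity; for the polyharmonic energy we follow them in expressing it as a moment of the force. None of the lattice estimates of \cite{BHO22} is needed.

The zeroth moment of a bubble vanishes, and its far field begins with a dipole term $Dx/|x|^2$. Near the bubble the host map is approximately affine, with gradient $A$. To leading order, the cost of attaching one to the other depends only on $A$ and $D$. Two further points decide its sign.
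\begin{itemize}
\item By conformal invariance, any point of the bubble can serve as its point at infinity. We can therefore always arrange that $D\neq0$, and higher multipoles never have to be compared.
\item The dipole can be rotated. For the polyharmonic energy the far-field equation is linear and the interaction is a multiple of $A:D$, so rotation suffices. For the $3$-energy the far-field equation is nonlinear, and we construct an explicit corrector joining $Ax$ to $Dx/|x|^2$ with a net gain of energy.
\end{itemize}

Strict inequalities obtained by gluing have a long history. They were used for harmonic maps in two dimensions by Brezis and Coron \cite{BC83} and Jost \cite{J84}, for Yang--Mills connections by Taubes \cite{T84}, and for Willmore surfaces by Bauer and Kuwert \cite{BK03}. Manton, Schroers and Singer \cite{MSS04} obtained attraction between Skyrme solitons by rotating their leading multipoles. The compactness arguments in \S\ref{sec:existence} are variants of those in \cite{SU81,DK98,GN13} and are included for completeness. Our contribution is the pair of interaction estimates in Theorems~\ref{thm:linear} and~\ref{thm:nonlinear}.

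\subsection{Outline}

In \S\ref{sec:general} we fix the setting and state the results on far fields and interactions. In \S\ref{sec:applications} we state the existence theorems that follow from them, and \S\ref{sec:conclusions} discusses their scope. The proofs occupy the rest of the paper: \S\ref{sec:far} treats the far field and the linear interaction, \S\ref{sec:matching} the nonlinear interaction, and \S\ref{sec:existence} the existence of minimisers.

\section{General Results}\label{sec:general}

\subsection{Models and Notation}

\paragraph{The Energies.}
The target is the unit sphere $S^m\subset\R^{m+1}$, $m\geq2$. We fix a point $N\in S^m$, identify its tangent space with $\R^m$, and write $\Pi(y)=y/|y|$. Matrices and tensors carry the Euclidean inner product $A:D$ and norm $|A|$. We identify $S^n$ with $\R^n\cup\{\infty\}$ by stereographic projection. M\"obius transformations are understood to preserve orientation.

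We consider two settings, each with $kp=n$.
\begin{description}
\item[(H)] $n=3$, $m=2$, $k=1$ and $p=3$. The domain $M$ is a closed, connected, oriented Riemannian $3$-manifold, and
\[ \E(u)=\int_M|\nabla u|^3 .\]
For $M=S^3$ this equals $\int_{\R^3}|\nabla u|^3\,dx$.
\item[(P)] $n=2k\geq4$ and $p=2$. The domain is $M=S^n$, and
\[ \E(u)=\int_{\R^n}|\nabla^ku|^2\,dx .\]
\end{description}
In both settings $e(u)$ denotes the integrand, and the admissible maps form the space
\[ X(M)=W^{k,p}(M;S^m)\subset W^{1,n}(M;S^m). \]
On $S^n$, both energies are invariant under M\"obius transformations and under rotations of the target.

In setting (P) we write $P=(-\Delta)^k$. We use the identity
\[ P=\Big(\frac{2}{1+|x|^2}\Big)^nP_{S^n}, \]
where $P_{S^n}$ acts on spherical harmonics of degree $j$ as multiplication by $j(j+1)\cdots(j+n-1)$; see \cite{B93}. Thus $\E(u)+\|u\|^2_{L^2(S^n)}$ is equivalent to $\|u\|^2_{W^{k,2}(S^n)}$. Moreover, if $a$ and $b$ are smooth vector-valued functions on $S^n$, then
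\begin{equation}\label{eq:P}
\int_{\R^n}\nabla^ka:\nabla^kb=\int_{\R^n}Pa\cdot b
\qquad\text{and}\qquad |Pa(x)|\lesssim(1+|x|)^{-2n}.
\end{equation}

\paragraph{Homotopy Classes.}
We recall the following facts from \cite{SU83,BN95}. Let $u^t$ denote the average of $u\in X(M)$ over geodesic balls of radius $t$. There are $\eps_0,s_0>0$ such that, if $s\leq s_0$ and
\begin{equation}\label{eq:small}
\sup_{x\in M}\int_{B_s(x)}|\nabla u|^n\leq3\eps_0,
\end{equation}
then $|u^t|\geq\frac12$ for $0<t\leq s$. The maps $\Pi(u^t)$ then lie in a single homotopy class $[u]$, which is the usual one if $u$ is continuous. Smooth maps are dense in $X(M)$, and $[u]$ is locally constant on $X(M)$.

Linear interpolation between the averages gives a criterion that we will use twice:
\begin{equation}\label{eq:sameclass}
\begin{gathered}
\text{if $u$ and $\tilde u$ satisfy \eqref{eq:small} with the same $s$,}\\
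\text{and $\|u-\tilde u\|_{L^1}\leq c\,s^n$, then $[u]=[\tilde u]$.}
\end{gathered}
\end{equation}
Here $c>0$ depends only on $M$.

The group $\pi_n(S^m)$ acts on the classes of maps $M\to S^m$ by insertion in an oriented ball. We write this action as $\alpha+\gamma$; for $M=S^n$ it is the group law. We set
\[ I_M(\alpha)=\inf\{\E(u): u\in X(M),\ [u]=\alpha\},\qquad I=I_{S^n}, \]
and call $u$ a \emph{minimiser} if $\E(u)=I_M([u])$.

\paragraph{Regularity.}
In setting (H), \eqref{eq:sameclass} shows that a minimiser also minimises among all maps that agree with it outside a sufficiently small ball. Local minimisers of the $n$-energy in dimension $n$ have no singular points and are of class $C^1$, with H\"older continuous gradient \cite{HL87,L88}; see also \cite{DK98}.

In setting (P), a minimiser is weakly polyharmonic in every stereographic chart. Weakly $k$-polyharmonic maps from domains of $\R^{2k}$ into compact manifolds are smooth \cite{CWY99,GS09}. A minimiser is therefore smooth on $S^n$, and it satisfies
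\begin{equation}\label{eq:EL}
Pu=\Lambda_u\,u,\qquad \Lambda_u:=u\cdot Pu.
\end{equation}

\subsection{The Far Field of a Bubble}

By a \emph{bubble} we mean a non-constant minimiser on $S^n$. In setting (P), let $\kappa>0$ be the constant for which $P\big(\kappa\log\frac1{|x|}\big)=\delta_0$.

\begin{proposition}\label{prop:far}
Let $v$ be a bubble. After rotations of $S^n$ and $S^m$,
\begin{equation}\label{eq:far}
v(x)=N+\frac{Dx}{|x|^2}+r(x),\qquad D\in\R^{m\times n}\setminus\{0\}.
\end{equation}
As $|x|\to\infty$, the remainder satisfies $|r|+|x||\nabla r|=o(|x|^{-1})$ in setting \textup{(H)}, and $|\nabla^lr|\lesssim|x|^{-2-l}$ for all $l\geq0$ in setting \textup{(P)}.

In setting \textup{(P)}, the first two moments of the force $Pv$ are
\begin{equation}\label{eq:moments}
\int_{\R^n}Pv\,dx=0,\qquad \int_{\R^n}Pv\otimes x\,dx=\kappa^{-1}D.
\end{equation}
\end{proposition}

We call $D$ the \emph{dipole tensor}. Let $O\in SO(m)$ act as a rotation about $N$, and let $R\in SO(n)$ and $\lambda>0$. The map $Ov(Rx/\lambda)$ is then a bubble with the same class and energy as $v$, and its dipole tensor is $\lambda ODR$.

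\subsection{The Interaction with a Host Map}\label{sec:interaction}

Let $u$ be a non-constant minimiser on $M$, and choose a point at which its differential does not vanish. We centre oriented coordinates there, normal in setting (H) and stereographic in setting (P). After rotating the target,
\[ u(0)=N,\qquad A:=\nabla u(0)\in\R^{m\times n}\setminus\{0\}. \]
Let $v$ be a bubble satisfying \eqref{eq:far}. In setting (P) the interaction has a simple expansion.

\begin{theorem}\label{thm:linear}
In setting \textup{(P)}, for small $\lambda>0$ the map
\[ U_\lambda=\Pi\big(u+v(\cdot/\lambda)-N\big) \]
lies in the class $[u]+[v]$, and
\[ \E(U_\lambda)=\E(u)+\E(v)-\frac{2\lambda}{\kappa}\,A:D+O\big(\lambda^2|\log\lambda|\big). \]
\end{theorem}

In setting (H) the host and the dipole cannot simply be superposed. Nevertheless, there is a gain for every pair of ranks and singular values.

\begin{theorem}\label{thm:nonlinear}
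In setting \textup{(H)}, after suitable rotations and a dilation of $v$, there are maps $U_\eps\in X(M)$ in the class $[u]+[v]$ such that, as $\eps\to0$,
\[ \E(U_\eps)\leq\E(u)+\E(v)-\frac{2\pi}{9}\big(|A|^3+|D|^3\big)\,\eps^3+o(\eps^3). \]
\end{theorem}

Together these estimates show that every bubble is bound by every non-constant host.

\begin{theorem}\label{thm:binding}
In either setting, let $u$ be a non-constant minimiser on $M$ and let $v$ be a bubble. Then
\[ I_M([u]+[v])<\E(u)+\E(v). \]
\end{theorem}

\section{Minimisers in Homotopy Classes}\label{sec:applications}

\subsection{Hopf classes}

We identify $\pi_3(S^2)$ with $\Z$ through the Hopf invariant. Our main result is the following.

\begin{theorem}\label{thm:hopf}
For every $Q\in\Z$ there is a $C^1$ map $u:S^3\to S^2$ of Hopf invariant $Q$ that minimises $\int_{S^3}|\nabla u|^3$ in its homotopy class. Moreover:
\begin{enumerate}
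\item $I(Q_1+Q_2)<I(Q_1)+I(Q_2)$ for all non-zero $Q_1,Q_2$;
\item if $Q\neq0$, every minimising sequence of smooth maps has a subsequence that converges strongly in $W^{1,3}$ after composition with M\"obius transformations.
\end{enumerate}
\end{theorem}

By conformal invariance, the Nicole model on $\R^3$ therefore has a soliton of least energy for every Hopf charge.

\begin{remark}
The corresponding statement for maps $S^3\to S^3$ is false. Our proof uses the fact that a $2\times3$ matrix has a kernel, so that $A$ and $D$ can be aligned without reversing an orientation. For square matrices the sign of the determinant obstructs this.
\end{remark}

\subsection{Closed three-manifolds}

On other domains the same argument applies whenever topology prevents the host map from being constant.

\begin{theorem}\label{thm:manifold}
Let $M$ be a closed, connected, oriented Riemannian $3$-manifold. Let $\alpha$ be a homotopy class of maps $M\to S^2$ that pulls back a generator of $H^2(S^2;\Z)$ to a non-zero element of $H^2(M;\Z)$. Then $\alpha$ contains a $C^1$ minimiser of $\int_M|\nabla u|^3$.
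\end{theorem}

\subsection{Polyharmonic spheres}

In setting (P) no condition on the target dimension is needed.

\begin{theorem}\label{thm:poly}
Let $n\geq4$ be even and let $m\geq2$. Every element of $\pi_n(S^m)$ contains a smooth minimiser of $\int_{\R^n}|\nabla^{n/2}u|^2\,dx$. Moreover:
\begin{enumerate}
\item $I(\beta+\gamma)<I(\beta)+I(\gamma)$ for all non-zero $\beta,\gamma$;
\item in a non-zero class, every minimising sequence of smooth maps has a subsequence that converges strongly in $W^{n/2,2}(S^n)$ after composition with M\"obius transformations.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n=m=4$ this gives minimising biharmonic maps of every degree, and their energy is strictly subadditive. This contrasts with the Dirichlet energy of maps $S^2\to S^2$, whose minimum is proportional to the absolute value of the degree.
\end{remark}

\section{Conclusions and Outlook}\label{sec:conclusions}

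For the energies considered here, a bubble interacts with its host through a single tensor, and that interaction can always be made attractive. This excludes the loss of topology along minimising sequences. We close with the limitations of the argument.

\begin{itemize}
\item \emph{The $n$-energy for $n>3$.} Lemma~\ref{lem:corrector} is a quantitative estimate, and its margin is specific to three dimensions. We make no claim about the sign of the nonlinear interaction for general $n$ and $m$.
\item \emph{Constant hosts.} If the cohomology class in Theorem~\ref{thm:manifold} vanishes and $M$ is not conformal to $S^3$, a minimising sequence could converge weakly to a constant. The bubble would then interact only with the geometry of $M$. We do not treat this case.
\item \emph{Odd dimensions.} For odd $n$ the operator $(-\Delta)^{n/2}$ is nonlocal. We expect Theorem~\ref{thm:poly} to persist, but our compactness argument uses locality.
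\item \emph{Energies with a length scale.} In the Skyrme and Faddeev models the point at infinity cannot be moved, and the dipole of a soliton may vanish \cite{MSS04}. The present argument does not apply to them.
\end{itemize}

\section{Proofs - Far Fields and the Linear Interaction}\label{sec:far}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
Since $v$ is $C^1$ and non-constant, its differential is non-zero at some point. Rotate $S^n$ so that this point is $\infty$, and rotate $S^m$ so that $v(\infty)=N$. The map $\tilde v(x)=v(x/|x|^2)$ is $C^1$ near the origin, and it is smooth in setting (P). The matrix $D:=\nabla\tilde v(0)$ is non-zero and takes values in the tangent space at $N$. Taylor's theorem for $\tilde v$ gives \eqref{eq:far} and the bounds on $r$.

In setting (P), let $F=Pv$ and
\[ V(x)=\kappa\int_{\R^n}\log\frac1{|x-y|}\,F(y)\,dy. \]
For $|y|\leq|x|/2$ we have
\[ \log\frac1{|x-y|}=-\log|x|+\frac{x\cdot y}{|x|^2}+O\Big(\frac{|y|^2}{|x|^2}\Big). \]
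By \eqref{eq:P}, the region $|y|>|x|/2$ contributes $O(|x|^{-n}\log|x|)$, both to $V$ and to the integral of the first two terms of this expansion against $F$. Hence
\[ V(x)=-\kappa\log|x|\int F+\kappa\Big(\int F\otimes y\Big)\frac{x}{|x|^2}+O(|x|^{-2}). \]
The function $v-V$ is polyharmonic on $\R^n$ and grows at most logarithmically, so it is constant. Comparison with \eqref{eq:far} yields \eqref{eq:moments}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Write
\[ v_\lambda=v(\cdot/\lambda),\qquad f=u-N,\qquad g=v_\lambda-N,\qquad z=N+f+g,\qquad q=f\cdot g. \]
Since $|u|=|v_\lambda|=1$, we have $|z|^2=1+2q$. Set $d(x)=|x|+\lambda$. The smoothness of $u$ and $v$ on $S^n$ gives, for all $l\geq0$,
\[ |\nabla^lf|\lesssim\frac{d^{1-l}}{1+d},\qquad |\nabla^lg|\lesssim\lambda\,d^{-1-l}. \]
It follows that
\[ |\nabla^lz|\lesssim d^{-l},\qquad |\nabla^lq|\lesssim\frac{\lambda\,d^{-l}}{1+d}. \]
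In particular $U_\lambda$ is well defined and smooth on $S^n$ for small $\lambda$. It is within $O(\sqrt\lambda)$ of $u$ for $|x|\geq\sqrt\lambda$, and within $O(\sqrt\lambda)$ of $v_\lambda$ for $|x|\leq\sqrt\lambda$. On the sphere $|x|=\sqrt\lambda$ all three maps are close to $N$. Thus $[U_\lambda]=[u]+[v]$.

Write $U_\lambda=z+h$, where $h=\big((1+2q)^{-1/2}-1\big)z$. Then $h=-qz+O(\lambda^2)$ uniformly, and $|\nabla^kh|\lesssim\lambda d^{-k}(1+d)^{-1}$. Since $2k=n$,
\[ \int|\nabla^kh|^2\lesssim\lambda^2|\log\lambda|. \]
By \eqref{eq:P},
\begin{equation}\label{eq:expand}
\E(U_\lambda)=\E(u)+\E(v)+2J+2\int(Pu+Pv_\lambda)\cdot h+O(\lambda^2|\log\lambda|),
\end{equation}
where
\[ J:=\int Pv_\lambda\cdot f=\int Pu\cdot g. \]
We have $f(x)=Ax+O(|x|^2)$ on all of $\R^n$. The moment identity \eqref{eq:moments} therefore gives
\begin{equation}\label{eq:J}
J=\int Pv(y)\cdot f(\lambda y)\,dy=\frac\lambda\kappa\,A:D+O(\lambda^2).
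\end{equation}

To evaluate the last integral in \eqref{eq:expand}, let $(a,b)$ be either $(u,g)$ or $(v_\lambda,f)$, so that $z=a+b$. We have $|f|\lesssim|x|$, $|g|\lesssim\lambda/|x|$ and $n\geq4$, so \eqref{eq:P} implies in both cases
\[ \int|Pa|\,|b|^j\lesssim\lambda^j,\qquad j=0,1,2. \]
By \eqref{eq:EL}, $Pa=\Lambda_aa$ with $|\Lambda_a|=|Pa|$. Hence
\[ \int Pa\cdot h=-\int q\,(\Lambda_a+Pa\cdot b)+O(\lambda^2)=-\int q\,\Lambda_a+O(\lambda^2). \]
Now $q=(a-N)\cdot b$, and $N\cdot b=-\frac12|b|^2$ because $|N+b|=1$. So
\[ q\,\Lambda_a=Pa\cdot b+\tfrac12\Lambda_a|b|^2, \]
and $\int Pa\cdot h=-J+O(\lambda^2)$ in both cases. The interaction terms in \eqref{eq:expand} thus sum to $2J-4J+O(\lambda^2)$, and \eqref{eq:J} completes the proof.
\end{proof}

\section{Proofs - The Nonlinear Interaction}\label{sec:matching}

Throughout this section we work in setting (H). For real $a_1,a_2$ we use the notation
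\[ [a_1,a_2]=\begin{pmatrix}a_1&0&0\\0&a_2&0\end{pmatrix}. \]
We identify such matrices with points of the Euclidean plane. Note that $|B_1|/6=2\pi/9$.

\subsection{The corrector}

The next lemma changes the trace of a linear map on the unit sphere. The cost of the change is less than the energy that the linear map has inside the sphere.

\begin{lemma}\label{lem:corrector}
Let $A=[a_1,a_2]\neq0$ and $\delta=[\delta_1,\delta_2]$ satisfy
\[ A:\delta=0,\qquad |\delta|\leq(\sqrt2-1)\,|A|. \]
For all sufficiently large $R$ there is a smooth map $w:\{|x|\geq1\}\to\R^2$ such that $w=(A+\delta)x$ for $|x|=1$, $w=Ax$ for $|x|\geq R/2$, and
\[ \int_{1<|x|<R}|\nabla w|^3\leq|A|^3\Big(|B_R|-\tfrac16|B_1|\Big). \]
\end{lemma}

\begin{proof}
By homogeneity we may assume $|A|=1$. Set $\tau=|\delta|<\frac5{12}$. Since $\delta=\pm\tau[-a_2,a_1]$, the number
\[ \sigma:=a_1\delta_1=-a_2\delta_2 \]
satisfies $|\sigma|=|a_1a_2|\,\tau\leq\tau/2$.

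We correct $Ax$ by the harmonic dipole $\varphi(x)=\delta x/|x|^3$. Its gradient is
\[ Z:=\nabla\varphi=|x|^{-3}Y(\omega),\qquad Y(\omega)=\delta\,(\mathrm{Id}-3\,\omega\otimes\omega),\qquad \omega=\frac x{|x|}. \]
Let $\chi$ be smooth, with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. For $R>4$ define
\[ w=Ax+\chi(|x|/R)\,\varphi,\qquad Z_R=\nabla w-A. \]
Then $w$ has the required boundary values, and $Z_R\to Z$ in $L^2\cap L^4$ of $\{|x|>1\}$ as $R\to\infty$. By the divergence theorem,
\begin{equation}\label{eq:null}
\int_{|x|>1}A:Z_R=-\int_{S^2}A\omega\cdot\delta\omega=-|B_1|\,A:\delta=0.
\end{equation}

Write $|\nabla w|^2=1+t$ with $t=2A:Z_R+|Z_R|^2$. The arithmetic--geometric mean inequality gives
\[ |\nabla w|^3\leq\tfrac12\big(|\nabla w|^2+|\nabla w|^4\big)=1+\tfrac32t+\tfrac12t^2. \]
We integrate this over $1<|x|<R$ and use \eqref{eq:null} to remove the term linear in $Z_R$. This yields
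\[ \limsup_{R\to\infty}\Big(\int_{1<|x|<R}|\nabla w|^3-|B_R|\Big)\leq(K-1)\,|B_1|, \]
where
\[ K=\frac1{|B_1|}\int_{|x|>1}\Big(\tfrac32|Z|^2+2(A:Z)^2+2(A:Z)|Z|^2+\tfrac12|Z|^4\Big). \]
It suffices to show that $K<\frac45$.

Let $\av{\cdot}$ denote the mean over $\omega\in S^2$. For $j\geq2$ we have $\int_{|x|>1}|x|^{-3j}=|B_1|/(j-1)$, and therefore
\begin{equation}\label{eq:K}
K=\tfrac32\av{|Y|^2}+2\av{(A:Y)^2}+\av{(A:Y)|Y|^2}+\tfrac16\av{|Y|^4}.
\end{equation}
Since $(\mathrm{Id}-3\,\omega\otimes\omega)^2=\mathrm{Id}+3\,\omega\otimes\omega$ and $A:\delta=0$,
\[ |Y|^2=\tau^2+3(\delta_1^2\omega_1^2+\delta_2^2\omega_2^2),\qquad A:Y=-3\sigma(\omega_1^2-\omega_2^2). \]
Using $\av{\omega_1^2}=\frac13$, $\av{\omega_1^4}=\frac15$ and $\av{\omega_1^2\omega_2^2}=\frac1{15}$, we obtain
\begin{align*}
\av{|Y|^2}&=2\tau^2,\\
\av{(A:Y)^2}&=\tfrac{12}5\sigma^2\leq\tfrac35\tau^2,\\
\av{(A:Y)|Y|^2}&=-\tfrac65\,\sigma\,(\delta_1^2-\delta_2^2)\leq\tfrac35\tau^3,\\
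\av{|Y|^4}&=3\tau^4+\tfrac95(\delta_1^4+\delta_2^4)+\tfrac65\delta_1^2\delta_2^2\leq\tfrac{24}5\tau^4.
\end{align*}
Inserting these in \eqref{eq:K} and using $\tau<\frac5{12}$ gives
\[ K\leq\tfrac{21}5\tau^2+\tfrac35\tau^3+\tfrac45\tau^4<0.730+0.044+0.025<\tfrac45. \qedhere \]
\end{proof}

\subsection{Matching the host to the dipole}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
\emph{Normalisation.}
By the singular value decomposition, any $2\times3$ matrix can be brought to the form $[a_1,a_2]$, $a_1\geq a_2\geq0$, by multiplying it with $O\in O(2)$ on the left and $R\in O(3)$ on the right. Both can be chosen with determinant one. Indeed, multiplying by $\mathrm{diag}(1,-1)$ on the left and $\mathrm{diag}(1,-1,1)$ on the right preserves the normal form and changes the sign of $\det O$. Multiplying by $\mathrm{diag}(1,1,-1)$ on the right preserves it and changes only the sign of $\det R$.

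We rotate the coordinates at $0\in M$, the domain of $v$, and both targets about $N$ to put $A$ and $D$ in this form. No class or energy is changed. As points of the plane, $A$ and $D$ now have polar angles in $[0,\pi/4]$.

Let $G$ be the point with polar angle $\pi/8$ whose orthogonal projection on the line through $A$ is $A$ itself. Dilate $v$ so that $D$ is the orthogonal projection of $G$ on the line through $D$. Since $\tan(\pi/8)=\sqrt2-1$, Lemma~\ref{lem:corrector} applies to both pairs $(A,G-A)$ and $(D,G-D)$. Fix one $R$ that is large enough for both, and call the resulting maps $w_A$ and $w_D$. Both equal $Gx$ on the unit sphere.

\emph{The flat neck.}
On $\Omega=\{1/R<|x|<R\}$ define
\[ W(x)=\begin{cases}w_A(x),&|x|\geq1,\\ w_D(x/|x|^2),&|x|\leq1.\end{cases} \]
This map is Lipschitz. It equals $Ax$ near the outer boundary of $\Omega$ and $Dx/|x|^2$ near the inner boundary. The $3$-energy is invariant under inversion, so
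\begin{equation}\label{eq:neck}
\int_\Omega|\nabla W|^3\leq\big(|A|^3+|D|^3\big)\Big(|B_R|-\frac{2\pi}9\Big).
\end{equation}

\emph{Gluing.}
By the $C^1$ regularity of $u$ and by Proposition~\ref{prop:far},
\[ u_\eps(x):=\frac{u(\eps x)-N}{\eps}\to Ax,\qquad v_\eps(x):=\frac{v(x/\eps)-N}{\eps}\to\frac{Dx}{|x|^2} \]
in $C^1(\overline\Omega)$ as $\eps\to0$. Choose smooth cutoffs $\chi_+$ and $\chi_-$ with disjoint supports, equal to one near the outer and the inner boundary of $\Omega$ respectively. Set
\[ W_\eps=W+\chi_+\,(u_\eps-Ax)+\chi_-\Big(v_\eps-\frac{Dx}{|x|^2}\Big). \]
Then $W_\eps\to W$ in $W^{1,\infty}(\Omega;\R^3)$. Let $U_\eps=u$ outside the coordinate ball $\{|y|<\eps R\}$, and inside it let
\[ U_\eps(y)=\begin{cases}\Pi\big(N+\eps W_\eps(y/\eps)\big),&y/\eps\in\Omega,\\ v(y/\eps^2),&|y|\leq\eps/R.\end{cases} \]
This is a Lipschitz map $M\to S^2$. The neck, and the parts of $u$ and $v$ that have been removed, all take values within $O(\eps)$ of $N$. Hence $[U_\eps]=[u]+[v]$.

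\emph{Energy.}
The metric in normal coordinates is Euclidean up to $O(|y|^2)$. The map $W$ takes values in the tangent space at $N$, on which $\nabla\Pi(N)$ is the identity. The neck therefore has energy
\[ \eps^3\int_\Omega|\nabla W|^3+o(\eps^3). \]
The part of $u$ that has been removed has energy $\eps^3|A|^3|B_R|+o(\eps^3)$. The part of $v$ that has been removed is $\{|x|>1/(\eps R)\}$; by inversion, its energy is $\eps^3|D|^3|B_R|+o(\eps^3)$.

Finally, evaluating the energy of $v(y/\eps^2)$ in the metric of $M$ rather than the Euclidean one causes an error of at most
\[ C\eps^4\int_{\R^3}|x|^2|\nabla v|^3\,dx=O(\eps^4), \]
because $|\nabla v|\lesssim(1+|x|)^{-2}$. Adding these contributions and using \eqref{eq:neck} proves the theorem.
\end{proof}

\section{Proofs - Existence of Minimisers}\label{sec:existence}

We first deduce the binding inequality from the two interaction estimates.

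\begin{proof}[Proof of Theorem~\ref{thm:binding}]
In setting (H) the claim follows from Theorem~\ref{thm:nonlinear}.

In setting (P), by Theorem~\ref{thm:linear} it suffices to find $O\in SO(m)$ and $R\in SO(n)$ with $A:ODR>0$. Since $m\geq2$, some $O\in SO(m)$ maps a unit vector in the range of $D$ into the range of $A$. Then $A^TOD\neq0$. For $n\geq3$ the group $SO(n)$ spans $\R^{n\times n}$, so the function
\[ R\mapsto A:ODR=\operatorname{tr}(A^TODR) \]
does not vanish identically on $SO(n)$. Its mean over $SO(n)$ is zero, so it takes a positive value.
\end{proof}

\subsection{Minimising sequences}

The next three lemmas hold in both settings.

\begin{lemma}\label{lem:subadd}
For every class $\alpha$ and every $\gamma\in\pi_n(S^m)$,
\[ I_M(\alpha+\gamma)\leq I_M(\alpha)+I(\gamma). \]
\end{lemma}

\begin{proof}
Take smooth representatives $u$ of $\alpha$ and $v$ of $\gamma$. In coordinates centred at a point where $u$ has the value $c$, replace $u$ by
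\[ \Pi\big(c+\chi(x/r)(u-c)\big), \]
where $\chi$ is smooth, vanishes on $B_1$ and equals one outside $B_2$. For small $r$ the class is unchanged. The $k$-th derivatives of the new map are $O(r^{1-k})$ on $B_{2r}$, so the energy changes by $O(r^{n+p(1-k)})=O(r^p)$.

We may thus assume that $u=c$ on a ball $B_r$. By the same construction and the invariances of $\E$, we may assume that $v=c$ near $\infty$. Replacing $u$ on $B_r$ by $v(x/\lambda)$ gives maps in $\alpha+\gamma$ whose energy tends to $\E(u)+\E(v)$ as $\lambda\to0$.
\end{proof}

The following normalisation is the centring argument of Hersch \cite{H70}.

\begin{lemma}\label{lem:centre}
If $v:S^n\to S^m$ is continuous and not null-homotopic, there is a M\"obius transformation $\phi$ with $\int_{S^n}v\circ\phi=0$. Moreover, there is $c_0>0$ such that $\E(v)\geq c_0$ for every $v\in X(S^n)$ of mean zero.
\end{lemma}

\begin{proof}
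For $\zeta$ in the open unit ball of $\R^{n+1}$, let $\phi_\zeta$ be the standard M\"obius transformation of the ball that maps $0$ to $\zeta$. The mean of $v\circ\phi_\zeta$ over $S^n$ is a continuous function of $\zeta$, and it extends continuously to the closed ball with boundary values $v$. If it had no zero, its image under $\Pi$ would be a null-homotopy of $v$.

For the second statement, the Poincar\'e inequality gives $|S^n|=\int|v|^2\lesssim\E(v)^{2/p}$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $u_j$ be smooth maps in the class $\alpha$ with $\E(u_j)\to I_M(\alpha)$, and suppose that $u_j\rightharpoonup u$ in $W^{k,p}(M)$. Then there is $\gamma\in\pi_n(S^m)$ such that
\[ \alpha=[u]+\gamma\qquad\text{and}\qquad \E(u)+I(\gamma)\leq I_M(\alpha). \]
In particular, $u$ is a minimiser.
\end{lemma}

\begin{proof}
We pass to subsequences without further comment. By Rellich's theorem $u_j\to u$ in $L^1$, so $u\in X(M)$.

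\emph{Concentration points.}
Let $\nu$ be the weak limit of the measures $|\nabla u_j|^n\,d\mathrm{vol}$, and let $x_1,\dots,x_L$ be its atoms of mass at least $\eps_0$. There may be none. In setting (P) we rotate $S^n$ so that none of them is $\infty$. All other atoms have mass less than $\eps_0$. By compactness of $M$ we can therefore fix $s\leq s_0$ such that $u$ satisfies \eqref{eq:small} and
\begin{equation}\label{eq:nu}
\nu\big(\overline{B_{2s}(x)}\setminus\{x_1,\dots,x_L\}\big)\leq2\eps_0\qquad\text{for all }x\in M.
\end{equation}

Near each $x_i$ we use normal coordinates in setting (H) and Euclidean coordinates in setting (P). By the Sobolev embeddings $W^{k,p}\subset W^{l,n/l}$, the densities
\[ \rho_j=\sum_{l=1}^k|\nabla^lu_j|^{n/l} \]
are bounded in $L^1$ near $x_i$. We may assume that they converge weakly to a measure $\mu$.

Let $\eta>0$ be small. For all sufficiently small $r$, the balls $B_{2r}(x_i)$ are disjoint and $\mu\big(\overline{B_{2r}(x_i)}\setminus\{x_i\}\big)<\eta$. Then, for large $j$, there are radii $t=t_{i,j}\in(r,2r)$ with
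\begin{equation}\label{eq:slice}
t\int_{\partial B_t(x_i)}\rho_j\leq2\eta.
\end{equation}

\emph{Cutting along the spheres.}
Fix $i$ and $j$, and rescale $B_t(x_i)$ to the unit ball. Let $c$ be a value of $u_j$ on the unit sphere. By \eqref{eq:slice} and Morrey's inequality on $S^{n-1}$, we have $|u_j-c|\leq C\eta^{1/n}$ on that sphere. The inner cap
\[ \Pi\big(c+|x|\,(u_j(x/|x|)-c)\big),\qquad |x|\leq1, \]
has $n$-energy at most $C\eta$. Let $\tilde u_j$ be the map obtained from $u_j$ by inserting these caps in all $L$ balls.

We also need an outer cap. This is a function $V$ on $\{|x|\geq1\}$ that equals $c$ for $|x|\geq2$, has the same radial derivatives as $u_j$ of orders $0,\dots,k-1$ on the unit sphere, and satisfies
\begin{equation}\label{eq:cap}
\|V-c\|_{L^\infty}+\|V-c\|_{W^{k,p}}\leq C\eta^{1/n}.
\end{equation}
In setting (H), take $V=c+(2-|x|)_+\,(u_j(x/|x|)-c)$. In setting (P), \eqref{eq:slice} bounds the $l$-th radial derivative of $u_j-c$ in $H^{k-l}(S^{n-1})$ by $C\eta^{1/n}$, for $0\leq l\leq k-1$. The inverse trace theorem then provides $V$ with $\|V-c\|_{H^{k+1/2}}\leq C\eta^{1/n}$. This implies \eqref{eq:cap}, because $k+\frac12>\frac n2$.

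Let $v_{i,j}$ equal the rescaled map $u_j$ in the unit ball and $\Pi(V)$ outside it. The map $\Pi(V)$ has the same traces as $V$ up to order $k-1$, so $v_{i,j}\in X(S^n)$. By \eqref{eq:cap}, the chain rule and the Gagliardo--Nirenberg inequalities,
\begin{equation}\label{eq:bubbleenergy}
\E(v_{i,j})\leq(1+Cr^2)\int_{B_t(x_i)}e(u_j)+C\eta^{p/n}.
\end{equation}
The factor $1+Cr^2$ accounts for the metric in setting (H).

\emph{Homotopy classes.}
Both caps take values in a small neighbourhood of $c$. Hence
\[ \alpha=[\tilde u_j]+\gamma_j,\qquad \gamma_j:=\sum_{i=1}^L[v_{i,j}]. \]
Cover $M$ by finitely many balls of radius $s$, and apply \eqref{eq:nu} to the closed balls of twice that radius with the balls $B_r(x_i)$ removed. Together with the bound on the inner caps, this shows that $\tilde u_j$ satisfies \eqref{eq:small} when $\eta$ is small and $j$ is large. Also
\[ \|\tilde u_j-u\|_{L^1}\leq\|u_j-u\|_{L^1}+CLr^n. \]
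For small $r$ and large $j$, \eqref{eq:sameclass} gives $[\tilde u_j]=[u]$. Thus $\gamma_j$ belongs to the set
\[ \Gamma=\{\gamma\in\pi_n(S^m):\alpha=[u]+\gamma\}. \]

\emph{Energy.}
Let $M_r=M\setminus\bigcup_i\overline{B_{2r}(x_i)}$. By \eqref{eq:bubbleenergy} and Lemma~\ref{lem:subadd},
\[ \E(u_j)\geq\int_{M_r}e(u_j)+I(\gamma_j)-C\big(r^2+L\eta^{p/n}\big). \]
Let $j\to\infty$ and use weak lower semicontinuity. Then let $r\to0$, and finally $\eta\to0$. This gives
\[ I_M(\alpha)\geq\E(u)+\inf_{\gamma\in\Gamma}I(\gamma). \]
The infimum is attained. If $M=S^n$, then $\Gamma$ has only one element. In setting (H) we have $I(Q)\geq c|Q|^{3/4}$ for some $c>0$ by \cite{R98}, so only finitely many classes compete.

For an optimal $\gamma$, Lemma~\ref{lem:subadd} gives
\[ \E(u)+I(\gamma)\leq I_M(\alpha)\leq I_M([u])+I(\gamma), \]
so $u$ is a minimiser.
\end{proof}

\subsection{Conclusion of the proofs}

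\begin{proof}[Proof of Theorems~\ref{thm:hopf} and~\ref{thm:poly}]
Here $M=S^n$. The zero class contains the constant maps. For $\alpha\neq0$, take a minimising sequence of smooth maps. By Lemma~\ref{lem:centre} we may compose them with M\"obius transformations so that they have mean zero. A subsequence converges weakly to a map $u$ of mean zero. In particular, $u$ is non-constant and $\E(u)\geq c_0$. By Lemma~\ref{lem:split}, $u$ is a minimiser, and there is $\gamma$ with
\begin{equation}\label{eq:split}
\alpha=[u]+\gamma,\qquad \E(u)+I(\gamma)\leq I(\alpha).
\end{equation}

We claim that $\gamma=0$ whenever $\gamma$ contains a minimiser. Otherwise that minimiser is a bubble $v$, and Theorem~\ref{thm:binding} gives $I(\alpha)<\E(u)+I(\gamma)$. This contradicts \eqref{eq:split}.

Suppose now that some class contains no minimiser, and let $I_*$ be the infimum of $I$ over all such classes. Choose one of them, $\alpha$, with $I(\alpha)<I_*+c_0$. By \eqref{eq:split},
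\[ I(\gamma)\leq I(\alpha)-c_0<I_*, \]
so $\gamma$ contains a minimiser. By the claim $\gamma=0$, and $u$ is a minimiser in $\alpha$. This contradiction shows that every class contains a minimiser. Its regularity was recalled in \S\ref{sec:general}.

Statement~1 of both theorems now follows from Theorem~\ref{thm:binding}. For statement~2, the claim shows that $\gamma=0$ in \eqref{eq:split} for every centred minimising sequence. Thus $\E(u)=I(\alpha)$, and the energies converge to the energy of the weak limit. Strong convergence follows from uniform convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
Take a weakly convergent minimising sequence of smooth maps in $\alpha$, and let $u$ and $\gamma$ be given by Lemma~\ref{lem:split}. The classes $[u]$ and $\alpha=[u]+\gamma$ have representatives that agree outside a ball $B$. The restriction $H^2(M;\Z)\to H^2(M\setminus B;\Z)$ is injective, so the two classes induce the same map on second cohomology. By hypothesis this map is non-zero, and hence the minimiser $u$ is non-constant.

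If $\gamma\neq0$, then $\gamma$ contains a bubble by Theorem~\ref{thm:hopf}. Theorem~\ref{thm:binding} then gives $I_M(\alpha)<\E(u)+I(\gamma)$, contrary to Lemma~\ref{lem:split}. Therefore $\gamma=0$, and $u$ is a minimiser in $\alpha$.
\end{proof}

\end{document}
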